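\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{CoroB}{Corollary B}
\newtheorem*{TheoC}{Theorem C}
\newtheorem*{TheoD}{Theorem D}
\newtheorem*{CoroE}{Corollary E}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathcal{T}}
\def\M{\mathcal{M}}
\def\K{\mathcal{K}}
\def\E{\mathcal{E}}
\def\s{{\bf s}}
\def\Log{\operatorname{Log}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Lacunary directions at the endpoint]{Lacunary directional maximal operators at the endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much integrability is needed in order to differentiate integrals in lacunary directions. For planar directions which are lacunary of order $d$, the maximal operator over segments is of weak type $L(\log L)^{d+1}/\log\log L$, and the maximal operator over tubes is of weak type $L(\log L)^{d+1}$. Neither bound can be improved by any unbounded factor. In particular, $L\log L$ is not enough for the slopes $2^{-i}$. For Carbery's directions in $\R^n$, both operators are of weak type $L(\log L)^\alpha$ if and only if $\alpha\ge 2n-2$. The upper bounds rest on an extension of the Jessen--Marcinkiewicz--Zygmund theorem to trees of sheared frames.
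\end{abstract}

\maketitle

\section*{Introduction}

Given $n\ge2$ and a countable set of directions $\Omega\subset\R^n\setminus\{0\}$, consider the maximal operators
$$
M_\Omega f(x)=\sup_{\omega\in\Omega}\sup_{r>0}\frac1{2r}\int_{-r}^r|f(x-t\omega)|\,dt,\qquad
\M_\Omega f(x)=\sup_{T\ni x}\frac1{|T|}\int_T|f|.
$$
Here $T$ runs over the tubes (round cylinders, no wider than they are long) whose axis is parallel to a member of $\Omega$, so that $M_\Omega f\le\M_\Omega f$ almost everywhere. Following work of Str\"omberg \cite{Str} and C\'ordoba--Fefferman \cite{CF}, Nagel, Stein and Wainger \cite{NSW} proved that these operators are bounded on $L^p$, for all $p>1$, when $\Omega$ is a lacunary sequence. This was extended to planar lacunary sets of finite order by Sj\"ogren and Sj\"olin \cite{SS}, to the directions
\begin{equation}\label{carbery}
\{(2^{k_1},\ldots,2^{k_n})\}_{k_1,\ldots,k_n\in\Z}
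\end{equation}
by Carbery \cite{C}, and to a class which contains all of these by Parcet and Rogers \cite{PR}. Kroc, Lee and Pramanik \cite{KLP}, correcting \cite{B}, have recently shown that there are no other examples in the plane. See \cite{DP} for a survey.

These theorems leave two questions open:
\begin{itemize}
\item[(i)] What is the largest Orlicz class whose integrals can be differentiated in lacunary directions?
\item[(ii)] How fast do the $L^p$--operator norms grow as $p$ tends to one?
\end{itemize}

For a positive function $\Phi$, we say that $M$ is of {\it weak type $L\Phi(L)$} if
$$
|\{Mf>\lambda\}|\le C\int\frac{|f|}{\lambda}\,\Phi\Big(\frac{|f|}{\lambda}\Big),\qquad\lambda>0.
$$
In expressions such as $L(\log L)^\alpha$, the logarithm is understood to be $\Log t=\log(e+t)$. For boxes with sides parallel to the axes, Jessen, Marcinkiewicz and Zygmund \cite{JMZ} found the answer to (i), which is $L(\log L)^{n-1}$. For lacunary directions one can obtain some power of the logarithm by following the constants in \cite{NSW} and extrapolating, and there are negative results for bases of rectangles \cite{Mo,DMR}. However, to the best of our knowledge, neither question had been answered even for $\Omega=\{(1,2^{-i})\}_{i\ge1}$. Testing $M_\Omega$ on a small disc suggests $L\log L$ in that case. We will see that the answer is
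$$
L\,\frac{(\log L)^2}{\log\log L}.
$$

We begin with a general theorem, in which the coordinate axes are allowed to move. A {\it frame} is a basis $(e_1,\ldots,e_n)$ of $\R^n$, and its {\it boxes} are the sets $\{\sum y_ae_a:|y_a|\le s_a\}$ with $s_1,\ldots,s_n>0$. A {\it shear of type $(j,k,i)$}, where $j\neq k$ and $i\in\Z$, replaces $e_j$ by
$$
e_j'=\sum_{a=1}^n\theta_ae_a,\qquad\text{with}\quad\theta_j=1\quad\text{and}\quad 2^i\le|\theta_k|<2^{i+1},
$$
and leaves the other vectors alone. We consider rooted trees with a frame at each vertex, in which each child is obtained from its parent by a shear of a specified type. Such a child {\it fits} a vector $\omega=\sum\omega_ae_a$, written in the frame of the parent, if
$$
|\omega_k|\le2|\omega_j\theta_k|\qquad\text{and}\qquad|\omega_j\theta_a|\le2|\omega_a|\quad\text{for all }a.
$$
We say that
\begin{itemize}
\item the empty list is {\it resolved} at every vertex;
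\item a list of vectors $(\omega^1,\ldots,\omega^m)$ is {\it resolved at $v$} if $(\omega^2,\ldots,\omega^m)$ is resolved at $v$ and, whenever $j\ne k$ and $\omega^1_j\omega^1_k\neq0$ in the frame of $v$, the whole list is resolved at some child of type $(j,k,\cdot)$ or $(k,j,\cdot)$ which fits $\omega^1$.
\end{itemize}
The tree $\T$ is {\it lacunary} if each vertex has at most $\nu$ children of each type, for some fixed $\nu$, and each of its frames, listed in a suitable order, is resolved at the root. We write
$$
\M_\T f(x)=\sup_R\frac1{|R|}\int_{x+R}|f|,
$$
where $R$ runs over all the boxes of all the frames of $\T$.

\begin{TheoA}
Let $\T$ be a lacunary tree of height at most $d$ in $\R^n$. Then $\M_\T$ is of weak type $L(\log L)^{n+d-1}$, with a constant that depends only on $n$, $d$ and $\nu$.
\end{TheoA}

When $d=0$ this is the strong maximal theorem. Each generation of shears costs one more logarithm, and the exponent is sharp for every $n$ and $d$.

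The classical sets of directions can all be placed in such trees. A set of slopes $\Theta\subset[-1,1]$ is {\it lacunary of order $0$} if it consists of a single point, which we call its centre. It is {\it lacunary of order $d$} if there is a centre $c\in\R$ such that each of the sets $\Theta\cap(c\pm[2^i,2^{i+1}))$, $i\in\Z$, is a union of boundedly many sets of order at most $d-1$, with the same bound throughout the recursion. A planar set of directions is lacunary of order $d$ if it is a finite union of rotated copies of sets $\{(1,\theta)\}_{\theta\in\Theta}$ with $\Theta$ of order at most $d$. This includes the planar sets of order $d$ in the sense of \cite{PR}.

\begin{CoroB}
The operators $M_\Omega$ and $\M_\Omega$ are of weak type
\begin{itemize}
\item[(a)] $L(\log L)^{d+1}$, if $\Omega\subset\R^2$ is lacunary of order $d$;
\item[(b)] $L(\log L)^{2n-2}$, if $\Omega\subset\R^n$ is given by \eqref{carbery};
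\item[(c)] $L(\log L)^{n}$, if $\Omega\subset\R^n$ and, for all $j\ne k$, each interval $[2^i,2^{i+1})$ contains $|\omega_k/\omega_j|$ for boundedly many $\omega\in\Omega$.
\end{itemize}
\end{CoroB}

The third case covers the Nagel--Stein--Wainger directions $(\vartheta_i^{a_1},\ldots,\vartheta_i^{a_n})$ and, more generally, the sets of order one of \cite{PR}. In the first case, segments behave slightly better than tubes.

\begin{TheoC}
Let $\Omega\subset\R^2$ be lacunary of order $d\ge1$. Then $M_\Omega$ is of weak type $L(\log L)^{d+1}/\log\log L$.
\end{TheoC}

For the lower bounds we use the model sets
$$
\Theta_d=\{2^{-i_1}+\cdots+2^{-i_d}:0<i_1<\cdots<i_d\},\qquad\Omega_{n,d}=\{1\}\times\Theta_d^{\,n-1}.
$$
Note that $\Omega_{2,d}$ is lacunary of order $d$, and that $\Omega_{n,1}$ is contained in \eqref{carbery}.

\begin{TheoD}
Let $d\ge1$ and let $\Phi$ be nondecreasing. If $M_{\Omega_{n,d}}$ is of weak type $L\Phi(L)$, then for some $c>0$ and all large $t$,
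$$
\Phi(t)\ge c\,\Big(\frac{(\log t)^{d+1}}{\log\log t}\Big)^{n-1}.
$$
If $\M_{\Omega_{2,d}}$ is of weak type $L\Phi(L)$, then $\Phi(t)\ge c\,(\log t)^{d+1}$ for all large $t$.
\end{TheoD}

Thus, for Carbery's directions, both operators are of weak type $L(\log L)^\alpha$ if and only if $\alpha\ge2n-2$. This is twice the exponent of the strong maximal operator. When $n\ge3$ we do not determine the best power of $\log\log L$ in (b), we do not claim that (c) is sharp, and we do not treat every set of \cite{PR}. In the plane the upper and lower bounds coincide, which answers both questions.

\begin{CoroE}
Let $\Omega=\Omega_{2,d}$ with $d\ge1$, and let $\Phi\ge1$ be nondecreasing. The averages over segments centred at $x$ with directions in $\Omega$ converge to $f(x)$ almost everywhere as their length tends to zero, for all $f$ with $|f|\Phi(|f|)\in L^1_{\rm loc}$, if and only if
$$
\liminf_{t\to\infty}\,\Phi(t)\,\frac{\log\log t}{(\log t)^{d+1}}>0.
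$$
The same is true for tubes, with the factor $\log\log t$ removed. Moreover, for $1<p\le2$,
$$
\|M_\Omega\|_{p\to p}\approx\frac{1}{(p-1)^{d+2}\log\frac2{p-1}}\qquad\text{and}\qquad\|\M_\Omega\|_{p\to p}\approx\frac1{(p-1)^{d+2}}.
$$
The sufficiency and the upper bounds hold for every planar set which is lacunary of order $d$.
\end{CoroE}

In the first section we prove Theorem A. We keep the frequency splitting of \cite{NSW} and the inclusion--exclusion of cones of \cite{PR}, but we abandon the bootstrapping argument with which they pass below $L^2$. Its place is taken by an $L^2$--estimate in which each Littlewood--Paley piece of $f$ is weighted by a decreasing function of the average of $f$ over the dual box. Such estimates can be iterated along directions which depend on the scales already chosen. They are proved by applying the heat operator to a convex function, in the tradition of \cite[Chapter IV]{Stein} and \cite{PV}. We return to the maximal function by sorting wavelets into levels, much as in the product Calder\'on--Zygmund decomposition of Chang and Fefferman \cite{ChF}. For boxes parallel to fixed axes, weighted square functions and the removal of unseen martingale differences also appear in Martikainen's recent proof of Zygmund's conjecture \cite{Ma}.

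In the second section we construct the trees for Corollary B. In the third we prove Theorem C, where the gain comes from an entropy bound for projections of $f$. In the fourth section we prove Theorem D using Riesz products, and in the final section we deduce Corollary E.

\section{Proof of Theorem A}

By homogeneity and monotone convergence, we can suppose that $\lambda=1$ and that $f$ is nonnegative, bounded and compactly supported.

Given a frame, we write $\xi_a=\xi\cdot e_a$ and denote by $R(\s)$ the box with sides $\s=(s_1,\ldots,s_n)$. Two boxes are {\it comparable} if each lies in a bounded dilate of the other. For a box $R$, we let $|\cdot|_R$ be the norm with unit ball $R$, and set
$$
\rho^N_R(y)=|R|^{-1}(1+|y|_R)^{-N}.
$$
On the line we abbreviate $\rho^N_{[-s,s]}$ to $\rho^N_s$. We write $b(D)$ for the operator with Fourier multiplier $b$, and say that $b$ is {\it adapted} to $R(\s)$ if $b(\xi)=\beta(s_1\xi_1,\ldots,s_n\xi_n)$ with $\beta$ in a bounded subset of $C_c^\infty(\R^n)$. Like the implicit constants, this subset may change from line to line. An adapted multiplier is also adapted to any comparable box, of any frame, and its kernel is $O(\rho_R^N)$ for every $N$.

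We fix an even, real, smooth $\psi$, supported in $\{1/2\le|\xi|\le2\}$, such that $\sum_{s\in2^\Z}\psi(s\xi)^2=1$ for $\xi\ne0$. We let $\Delta_\s$ be the operator with multiplier $\prod_a\psi(s_a\xi_a)$, and refer to the support of this multiplier as a {\it tile}. Sums over scales are always dyadic.

Our weights are built from the functions
$$
\Psi_{-1}(w)=\frac1{(1+w)^2}\qquad\text{and}\qquad\Psi_m(w)=\frac{(\Log w)^m}{1+w},\quad m\ge0.
$$
They satisfy $\Psi_m(w)\lesssim A^2\Psi_m(w')$ whenever $0\le w'\le Aw$ and $A\ge1$. Since $\rho_R^N*f(y)\le(1+|x-y|_R)^N\rho_R^N*f(x)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{stable}
\int|b(D)g|^2\,\Psi_m(\rho^N_R*f)\lesssim\int|g|^2\,\Psi_m(w)
\end{equation}
whenever $b$ is adapted to $R$ and $0\le w\lesssim\rho_R^N*f$. Here $f$ may be any nonnegative bounded function.

The first lemma says that a Littlewood--Paley decomposition in one direction costs one logarithm.

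\begin{lemma}\label{one}
Let $m\ge0$ and $N\ge2$. Then for $g\in L^2(\R)$ and bounded $w\ge0$,
$$
\sum_s\int|\psi(sD)g|^2\,\Psi_{m-1}(\rho_s^N*w)\lesssim\int|g|^2\,\Psi_m(w).
$$
\end{lemma}

\begin{proof}
We can suppose that $g$ is real. Let $h(w)=1+w+\log(1+w)$ if $m=0$. If $m\ge1$, let $h(w)=z/\ell^m$, where $z=w+e^{2m+2}$ and $\ell=\log z$, so that
$$
h'=\frac1{\ell^{m}}\Big(1-\frac m\ell\Big)\qquad\text{and}\qquad-h''=\frac m{z\ell^{m+1}}\Big(1-\frac{m+1}\ell\Big).
$$
In both cases, $1/h\approx\Psi_m\ge\Psi_{m-1}$ and $-h''/(h')^2\approx\Psi_{m-1}$. Let $G(x,t)$ and $W(x,t)$ solve the heat equation with initial data $g$ and $w$. Evaluating $h$ and its derivatives at $W$, and writing $Z=GW_xh'/h$, we have
$$
(\partial_x^2-\partial_t)\frac{G^2}{h(W)}=\frac2h\,(G_x-Z)^2-\frac{h''}{(h')^2}\,Z^2\gtrsim G_x^2\,\Psi_{m-1}(W).
$$
For $t>0$, the function $G^2/h(W)$ and its derivatives are integrable in $x$. As $t\to0$, it converges in $L^1$ to $g^2/h(w)$. Integrating, we obtain
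$$
\int_0^\infty\!\!\int G_x^2\,\Psi_{m-1}(W)\,dx\,dt\lesssim\int g^2\,\Psi_m(w).
$$
Now if $s^2\le t\le4s^2$, then $W(\cdot,t)\lesssim\rho_s^N*w$ and $\psi(sD)g=s\,b(D)G_x(\cdot,t)$, where $b(\xi)=\psi(s\xi)e^{t\xi^2}/(is\xi)$ is adapted to $[-s,s]$. By \eqref{stable}, the term of our sum with index $s$ is bounded by a multiple of the part of the double integral where $s^2\le t\le4s^2$. Summing in $s$ completes the proof.
\end{proof}

Next we attach cones to the tree. Fix an even $\chi\in C_c^\infty(\R)$, with $0\le\chi\le1$, equal to one on $[-4n,4n]$. For a child $v'$ of $v$, of type $(j,k,i)$ and with coefficients $\theta_a$, we define, in the frame of $v$,
$$
\kappa_{v'}(\xi)=\chi\Big(\frac{\xi_j}{\theta_k\xi_k}\Big)\prod_{a=1}^n\chi\Big(\frac{\theta_a\xi_a}{\xi_j}\Big).
$$
On its support,
\begin{equation}\label{cone}
|\theta_a\xi_a|\lesssim|\xi_j|\approx|\theta_k\xi_k|\qquad\text{for all }a.
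\end{equation}
A tile of $v$ determines $|\xi_j/\xi_k|$ up to a constant factor. Hence {\it only boundedly many of the $\kappa_{v'}$ are not identically zero on a given tile}. Moreover, each of them agrees on the tile with a multiplier adapted to the corresponding box.

We define indexed families of multipliers $\K_v$ recursively. At the root, the family consists of the constant $1$. For a child $v'$ of $v$, it consists of the products $K\prod_{u\in\Gamma}\kappa_u$, where $K\in\K_v$ and $\Gamma$ is a finite set of children of $v$ which contains $v'$. We put $N_l=2^{d-l}(n+1)$ and define
$$
\E_l(m)=\sum_{v\text{ of depth }l}\ \sum_{K\in\K_v}\sum_\s\int|\Delta^v_\s K(D)f|^2\,\Psi_m\big(\rho^{N_l}_{R_v(\s)}*f\big),
$$
where $\Delta_\s^v$ and $R_v(\s)$ are taken in the frame of $v$.

\begin{lemma}\label{energy}
Let $m\ge-1$ and $0\le l\le d$. Then
$$
\E_l(m)\lesssim\int f\,(\Log f)^{m+n+l}.
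$$
\end{lemma}

\begin{proof}
For $l=0$ we apply Lemma~\ref{one} in each of the $n$ directions of the root frame. As the tensor product of the kernels $\rho_{s_a}^N$ is at most $\rho^N_{R(\s)}$, this gives $\E_0(m)\lesssim\int f^2\Psi_{m+n}(f)$. It will therefore suffice to prove that $\E_{l+1}(m)\lesssim\E_l(m+1)$.

Let $v$ have depth $l$ and write $N=N_l$. Fix a child $v'$ of type $(j,k,i)$, a member $K\mu$ of $\K_{v'}$ with $\mu=\prod_{u\in\Gamma}\kappa_u$, and the scales $s_a$ with $a\ne j$. The forms $\xi_a$ with $a\neq j$ are common to both frames. Define $G$ by
$$
\widehat G=K\mu\widehat f\,\prod_{a\ne j}\psi(s_a\xi_a),
$$
and suppose that $G\ne0$. Put $\sigma=s_k/|\theta_k|$. By \eqref{cone} we have $\sigma|\theta_a|\lesssim s_a$ for $a\neq j$, and on the support of $\widehat G$ we have $|\xi\cdot e_j'|\lesssim|\xi_j|\approx1/\sigma$. Write $\s[t]$ for $\s$ with $s_j$ replaced by $t$. Then $R=R_{v'}(\s[\sigma])$ is comparable to $R_v(\s[\sigma])$, and $\psi(s_je_j'\cdot D)G$ vanishes unless $s_j\gtrsim\sigma$.

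For such $s_j$, the convolution of $\rho_R^N$ with $\rho^N_{s_j}$ in the direction $e_j'$ is $O(\rho^{N/2}_{R_{v'}(\s)})$. To see this, bound $\rho_R^N$ by a product of two kernels of exponent $N/2$, one in the $j$th coordinate and one in the remaining coordinates, and use that $\rho_\sigma^{N/2}*\rho_{s_j}^{N}\lesssim\rho_{s_j}^{N/2}$ on the line. Applying Lemma~\ref{one} on the lines parallel to $e_j'$, with $w=\rho_R^N*f$, we obtain
$$
\sum_{s_j}\int|\psi(s_je_j'\cdot D)G|^2\,\Psi_m\big(\rho^{N/2}_{R_{v'}(\s)}*f\big)\lesssim\int|G|^2\,\Psi_{m+1}(\rho_R^N*f).
$$
Now
$$
G=\sum_{t\approx\sigma}\mu(D)\psi(te_j\cdot D)\,\Delta^v_{\s[t]}K(D)f,
$$
and $\mu(\xi)\psi(t\xi_j)$ agrees on the tile of $\s[t]$ with a multiplier adapted to $R$. By \eqref{stable}, the last integral is controlled by the terms of $\E_l(m+1)$ indexed by $(v,K,\s[t])$, where we retain only the tiles on which $\mu$ is not identically zero. Each such term arises from boundedly many pairs $(v',\Gamma)$, and so we are done.
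\end{proof}

The next lemma is the only place where we use that the frames are resolved. It is an iteration of the decomposition in \cite[Section 1]{PR}. We fix a smooth $\phi$, supported in $[-1,1]$, whose inverse Fourier transform is nonnegative and is at least one on $[-1,1]$.

\begin{lemma}\label{decomp}
Suppose that $(\omega^1,\ldots,\omega^m)$ is resolved at $v$, where $m\le n$. Let $K\in\K_v$ and let $b$ be adapted to a box $B$ of $v$. Then
$$
b(\xi)K(\xi)\prod_{i=1}^m\phi(\omega^i\cdot\xi)
$$
is a sum of boundedly many terms $b'K'$. In each term, $K'\in\K_u$ for some vertex $u$, and $b'$ is adapted to a box of $u$ which contains $B$ and $\omega^1,\ldots,\omega^m$.
\end{lemma}

\begin{proof}
We use induction on $m+d-\operatorname{depth}(v)$, the case $m=0$ being trivial. Write $\omega=\omega^1$ and $B=R_v(\s)$. Fix $\eta\in C_c^\infty(\R^n)$ equal to one on $[-2,2]^n$, and set $\eta_\omega(\xi)=\eta(\omega_1\xi_1,\ldots,\omega_n\xi_n)$. We split $b=b\eta_\omega+b(1-\eta_\omega)$.

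The multiplier $b(\xi)\eta_\omega(\xi)\phi(\omega\cdot\xi)$ is adapted to the box of $v$ with sides $\max(s_a,|\omega_a|)$, which contains $B$ and $\omega$. So for the first part we can apply the induction hypothesis to $(\omega^2,\ldots,\omega^m)$.

On the support of $(1-\eta_\omega(\xi))\phi(\omega\cdot\xi)$, the largest of the numbers $|\omega_a\xi_a|$ is at least two, while $|\sum\omega_a\xi_a|\le1$. Thus the two largest are within a factor $2n$ of each other. The definition of a resolved list provides a child $u$ which fits $\omega$ for that pair of indices, and it follows that $\kappa_u(\xi)=1$. Let $\Sigma$ consist of one such child for each pair $\{j,k\}$ with $\omega_j\omega_k\ne0$. Then $\prod_{u\in\Sigma}(1-\kappa_u)$ vanishes on this support, so that there
$$
1=\sum_{\emptyset\ne\Gamma\subset\Sigma}(-1)^{|\Gamma|+1}\prod_{u\in\Gamma}\kappa_u.
$$
For each $\Gamma$ we choose $v'\in\Gamma$, of type $(j,k,i)$ say. Then $K\prod_{u\in\Gamma}\kappa_u$ belongs to $\K_{v'}$, and the whole list is resolved at $v'$.

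In order to apply the induction hypothesis at $v'$, it remains to replace $b$ and $b\eta_\omega$ by multipliers adapted to boxes of $v'$ which contain $B$. Both are adapted to boxes of $v$ which contain $B$, so it is enough to explain this for $b$. Let $t=\max(s_j,s_k/|\theta_k|)$. By \eqref{cone}, we have $|\theta_a\xi_a|\lesssim1/t$ for all $a$ on the support of $b\kappa_{v'}$. We may therefore replace $b$ by $b(\xi)\eta(ct\theta_1\xi_1,\ldots,ct\theta_n\xi_n)$ for a small constant $c$. This is adapted to the box of $v$ with sides $\max(s_a,t|\theta_a|)$. As its $j$th side is $t$, that box is comparable to the box of $v'$ with the same sides, a bounded dilate of which contains $B$.
\end{proof}

The final lemma recovers a level set from a weighted square function with no loss. The idea is that an average over $R$ sees only the wavelets whose boxes contain $R$. If $R$ is maximal, the weights of those wavelets are harmless.

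\begin{lemma}\label{synth}
Fix a frame in $\R^n$, $n\ge1$, and an integer $N>n$. Let $w\ge0$ be bounded and let $g=\sum_\s\Delta_\s F_\s$ with $\sum_\s\|F_\s\|_2^2<\infty$. Suppose that for each $x\in X$ there are a box $R$ and a multiplier $b$ adapted to $R$ such that
$$
|b(D)g(x)|\gtrsim1\qquad\text{and}\qquad\frac1{|R'|}\int_{x+R'}w\lesssim1\quad\text{for all boxes }R'\supset R.
$$
Then the outer measure of $X$ satisfies
$$
|X|\lesssim\sum_\s\int|F_\s|^2\,\Psi_{-1}\big(\rho^N_{R(\s)}*w\big).
$$
\end{lemma}

\begin{proof}
After a linear change of variables, the frame is the standard one. By \cite{D}, there is a multiresolution analysis of $L^2(\R)$ whose scaling function and orthonormal wavelet are real, compactly supported and $C^{6N}$, and whose wavelet has $6N$ vanishing moments. Let $h_Q$ be the tensor product basis, indexed by the products $Q$ of dyadic intervals. Let $z_Q$ be a corner of $Q$ and let $\ell_1,\ldots,\ell_n$ be its sidelengths. We write $|\cdot|_Q$ and $\rho_Q^N$ for the norm and kernel of $R(\ell_1,\ldots,\ell_n)$, and set
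$$
W_Q=1+\rho^N_Q*w(z_Q),\qquad\widetilde F_\s=\frac{|F_\s|}{1+\rho^N_{R(\s)}*w}.
$$

We first compare the two square functions. Let $\delta=\prod_a\min(s_a/\ell_a,\ell_a/s_a)$. The smoothness and the vanishing moments give
$$
|\Delta_\s h_Q(y)|\lesssim|Q|^{-1/2}\delta^{6N}(1+\delta|y-z_Q|_Q)^{-6N},
$$
while $1+\rho^N_{R(\s)}*w(y)\le\delta^{-N-1}(1+|y-z_Q|_Q)^NW_Q$. Hence
$$
\frac{|\langle g,h_Q\rangle|}{W_Q}\lesssim|Q|^{1/2}\sum_\s\delta\cdot\big(\rho_Q^{n+1}*\widetilde F_\s\big)(z_Q).
$$
The sum of $\delta$ over either set of scales is bounded, as is the sum of $|Q|\rho_Q^{n+1}(y-z_Q)$ over the $Q$ with given sidelengths. By Cauchy--Schwarz,
\begin{equation}\label{coef}
\sum_QW_Q^{-2}|\langle g,h_Q\rangle|^2\lesssim\sum_\s\|\widetilde F_\s\|_2^2.
\end{equation}

For $m\ge0$, let $g_m$ be the part of the wavelet expansion of $g$ for which $2^m\le W_Q<2^{m+1}$. We claim that for $x\in X$, with its multiplier $b$,
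\begin{equation}\label{gain}
|b(D)g_m(x)|\lesssim2^{-2m}\M_{\rm str}g_m(x),
\end{equation}
where $\M_{\rm str}$ is the strong maximal operator. Given this, the $L^2$--boundedness of $\M_{\rm str}$ yields
$$
|X|\lesssim\Big(\sum_m2^{-2m}\|g_m\|_2\Big)^2\lesssim\sum_m2^{-2m}\|g_m\|_2^2,
$$
and the lemma follows from \eqref{coef}.

To prove \eqref{gain}, we enlarge the sides of $R$ to powers of two and rescale each coordinate so that $R=[-1,1]^n$. Write $b(D)g_m(x)=\int g_mk$, where $k$ is a Schwartz bump centred at $x$. For dyadic $\Lambda\ge1$, let $P$ be the orthogonal projection onto the span of the $h_Q$ with all sidelengths greater than $1/\Lambda$. This is a tensor product of multiresolution projections. Its kernel is $O(\Lambda^n)$, is supported within $O(1/\Lambda)$ of the diagonal, and reproduces the polynomials of degree less than $6N$. By Taylor's theorem and the decay of $k$, the function $k'=P(k{\bf 1}_{x+\Lambda R})$ satisfies
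$$
|k(y)-k'(y)|\lesssim\Lambda^{-6N}(1+|x-y|)^{-n-1}.
$$

If $\langle k',h_Q\rangle\ne0$, then $\ell_a>1/\Lambda$ for all $a$, and $|x-z_Q|_Q\lesssim\Lambda^2$. The hypothesis on $w$, applied to the dilates of $\Lambda R(\ell_1,\ldots,\ell_n)\supset R$, gives $\rho_Q^N*w(x)\lesssim\Lambda^n$. Thus $W_Q\le C_0\Lambda^{3N}$ for some constant $C_0$. When $2^m>C_0$, we take the largest $\Lambda$ for which $C_0\Lambda^{3N}<2^m$. Then $\int g_mk'=0$, and \eqref{gain} follows from the bound for $k-k'$. When $2^m\le C_0$, \eqref{gain} is trivial.
\end{proof}

We can now complete the proof. Suppose that $\M_\T f(x)>1$. The boxes $R$ of the tree for which the average of $f$ over $x+R$ exceeds one have volume at most $\|f\|_1$. We choose one whose volume is more than half the supremum. If $R'$ is any box of the tree with $|R'|\ge c|R|$, where $0<c\le1$, then the average of $f$ over $x+R'$ is at most $2/c$. Indeed, if $|R'|<2|R|$, we can dilate $R'$ until its volume is $2|R|$.

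Write $R=\sum_{i}[-1,1]\,\omega^i$, where $(\omega^1,\ldots,\omega^n)$ is resolved at the root. Then
$$
\prod_{i=1}^n\phi(\omega^i\cdot D)f(x)\ge1.
$$
This multiplier has compact support, so it is unchanged when multiplied by a suitable $b$ adapted to a small box of the root. By Lemma~\ref{decomp}, there are a vertex $u$, a multiplier $K\in\K_u$, and a multiplier $b'$ adapted to a box of $u$ containing $R/n$, such that $|b'(D)K(D)f(x)|\gtrsim1$.

For each pair $(u,K)$, we apply Lemma~\ref{synth} to the set of these $x$, in the frame of $u$, with $w=f$, $g=K(D)f$ and $F_\s=\Delta_\s^ug$. Summing over the pairs and using Lemma~\ref{energy},
$$
|\{\M_\T f>1\}|\lesssim\sum_{l=0}^d\E_l(-1)\lesssim\int f\,(\Log f)^{n+d-1},
$$
as desired. \qed

\section{The classical lacunary sets}\label{classical}

Here we prove Corollary B. If $|\omega_j|\gtrsim|\omega|$, then a tube in the direction $\omega$, centred at the origin, is comparable to a box of the frame formed by $\omega$ and the standard vectors $e_a$ with $a\ne j$. It therefore suffices to find a lacunary tree of the right height which contains such a frame for each $\omega\in\Omega$. The lengths of the vectors play no role.

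\medskip

\noindent\textbf{Planar sets of order $d$.} After a finite splitting and rotations, we have a set of slopes $\Theta$ of order at most $d$. (The planar sets of \cite{PR} also reduce to this case. On a short arc, the ratio of coordinates used there, or its inverse, is comparable to the distance from the slope of $\omega$ to that of the nearest axis.)

The sets $\Theta_v$ which appear in the recursive definition form a tree of height at most $d$, and every slope is the centre $c_v$ of one of them. We can suppose that $c_v$ lies in the closed convex hull of $\Theta_v$. Indeed, if we move the centre to the nearest point of the hull, then each new dyadic interval meets at most two of the old ones inside the hull, and passing to subsets does not increase the order.

We give $v$ the frame $((1,c_v),(0,1))$. It is obtained from the frame of its parent $u$ by a shear of type $(1,2,\cdot)$ with coefficient $\theta_v=c_v-c_u$. Suppose that $u'$ is a child of $u$, and that $v$ is either $u'$ or a descendant of $u'$. All the centres from $u'$ downwards lie in one interval $c_u\pm[2^i,2^{i+1}]$, and so
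\begin{equation}\label{nest}
\frac12\le\frac{c_v-c_u}{\theta_{u'}}\le2\qquad\text{and}\qquad|\theta_v|\le|\theta_{u'}|.
\end{equation}
There are boundedly many children of each type, and \eqref{nest} shows that $u'$ fits $(1,c_v)$. This vector is trivially resolved at $v$, and hence it is resolved at every ancestor of $v$. Thus the list $((0,1),(1,c_v))$ is resolved at the root, and the tree is lacunary. For the same reason, so is the tree $\T'$ obtained by deleting the vertices of depth $d$. This proves (a).

\medskip

\noindent\textbf{Carbery's directions.} Each vertex will have a set of {\it active} indices. The root carries the standard frame, with every index active. For each ordered pair of distinct active indices $j,k$ and each $\theta\in2^\Z$, there is a child in which $e_j$ is replaced by $e_j+\theta e_k$ and $k$ ceases to be active. The height is $n-1$, and the frames required for tubes are obtained by always choosing the same $j$.

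Call a list {\it nested at $v$} if its members are multiples of $\sum_{a\in A_i}c_ae_a$ in the frame of $v$. Here $c_a\in2^\Z$, the $A_i$ are nonempty sets of active indices, and for $i<i'$ either $A_i\subset A_{i'}$ or $A_i\cap A_{i'}=\emptyset$. A nested list remains nested when its first member is deleted. If $j,k\in A_1$ are distinct, then every $A_i$ contains both or neither of them. The list is therefore nested at the child with $\theta=c_k/c_j$, and this child fits its first member. By induction, nested lists are resolved.

On the other hand, induction on the depth shows that each frame has the following properties in the standard coordinates. The supports of the active vectors partition $\{1,\ldots,n\}$, and the coordinates of their sum $\omega$ are powers of two. Every vector of the frame is a multiple of the restriction of $\omega$ to a subset of one of these supports, and any two of these subsets are nested or disjoint. Ordered by increasing size of support, the frame is then nested at the root. This proves (b).

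\medskip

\noindent\textbf{Sets of order one.} The root carries the standard frame. For each $\omega\in\Omega$ and each $j\ne k$ with $\omega_j\omega_k\ne0$, it has a child of type $(j,k,\cdot)$ in which $e_j$ is replaced by $\omega/\omega_j$. By hypothesis there are boundedly many children of each type. These children fit $\omega$, and $\omega$ is trivially resolved at each of them. Listing $\omega$ last, we see that every frame is resolved at the root. The height is one, which proves (c). \qed

\section{Proof of Theorem C}

We use the planar trees $\T$ and $\T'$ of the previous section. We write $A^v_rf(x)$ for the average of $f(x-t(1,c_v))$ over $|t|\le r$, and $M_vf=\sup_{r>0}A_r^v|f|$. If $v\in\T'$, then $M_vf\le\M_{\T'}f$ almost everywhere, and $\M_{\T'}$ is of weak type $L(\log L)^d$. So only the vertices of depth $d$ matter.

Since $\M_{\T'}$ has a logarithm to spare, we can afford to remove its level set at a much lower level than the one which interests us. Outside this set, an average over a segment can only be large if a projection of $f$ has large entropy.

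\begin{lemma}\label{leaf}
Let $f\ge0$ be bounded and compactly supported, and let $U=\{\M_{\T'}f>1\}$. For the vertices $v$ of depth $d$, there are functions $H_v\ge0$ such that
\begin{equation}\label{dom}
A_r^vf(x)\lesssim1+A^v_{Cr}H_v(x)\qquad\text{for almost every }x\notin U\text{ and all }r>0,
\end{equation}
and
\begin{equation}\label{entropy}
\sum_v\int H_v\log_+(H_v/C)\lesssim\int f\,(\Log f)^{d+1}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $v$, with parent $u$. We use coordinates $(y_1,y_2)$ with respect to the basis $(1,c_v)$, $(0,\theta_v)$. The Jacobian will be the same on both sides of our estimates. The segments are now horizontal, and squares are comparable to boxes of $u$.

The set $U$ is open and has finite measure. We decompose it into Whitney squares $Q$, whose dilates $\frac98Q$ have bounded overlap. The average of $f$ over any square which contains $Q$ is then $O(1)$. Let $\ell$ be the sidelength of $Q$, and let $\zeta_Q$ be a standard bump function, equal to one on $Q$ and supported in $\frac98Q$. Define
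$$
\pi g(y_2)=\frac1\ell\int\zeta_Q(y)^2g(y)\,dy_1,\qquad H=\pi f.
$$
We set $H_v(y)=H(y_2)$ for $y\in Q$, and $H_v=0$ outside $U$. We have $f\le1$ almost everywhere outside $U$, and the integral of $f$ over a horizontal section of $Q$ is at most that of $H_v$. Moreover, a square $Q$ within distance $r$ of $x\notin U$ has $\ell\lesssim r$. This proves \eqref{dom}.

Next we discard the frequencies that $\pi$ does not see. Fix an even, smooth $\tau$, supported in $\{|\xi_1|\le\frac1{16},\ \frac14\le|\xi_2|\le4\}$ and equal to one in a neighbourhood of $\{0\}\times\operatorname{supp}\psi$. Let $f_t=\tau(tD)f$. We claim that
\begin{equation}\label{main}
H=\sum_{t\le\ell}\psi(tD)^2\pi f_t+O(1).
\end{equation}
By scaling and translating, we can suppose that $Q$ is the unit square. Then $\sum_{t>1}\psi(tD)^2H=O(\|H\|_1)=O(1)$. For $t\le1$, we have $\psi(tD)^2\pi(f-f_t)(z)=\int fk$, where $\widehat k(\xi)$ is a constant multiple of
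$$
(1-\tau(t\xi))\int\widehat{\zeta_Q^2}(\xi_1,\xi_2-\eta)\,\psi(t\eta)^2e^{-iz\eta}\,d\eta.
$$
Wherever this integrand contributes, $|\xi-(0,\eta)|\gtrsim1/t$. Thus $\widehat k$ and its derivatives up to order three are $O(t)$ in $L^1$, so that $|k(y)|\lesssim t(1+|y|)^{-3}$ and $\int fk=O(t)$. Summing in $t$ gives \eqref{main}.

We now bound the entropy of $H$. For $\mu>0$, let $X_\mu\subset\R$ be the set where the centred Hardy--Littlewood maximal function of $H$ exceeds $\mu$. The Calder\'on--Zygmund decomposition at height $2\mu$ gives Stein's reverse inequality \cite{S2},
$$
\int_{\{H>2\mu\}}H\le4\mu|X_\mu|.
$$
For $z\in X_\mu$, choose $r$ within a factor two of the supremum of the radii for which the average of $H$ centred at $z$ exceeds $\mu$. Then $\phi(rD)H(z)\ge2\mu$, and the averages over all larger radii are at most $2\mu$. When $\mu$ exceeds a large constant, the error in \eqref{main} contributes at most $\mu$ to $\phi(rD)H(z)$. We can then apply Lemma~\ref{synth} on the line, with $w=H/\mu$ and $F_t=\mu^{-1}\psi(tD)\pi f_t$ for $t\le\ell$, to get
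$$
\int_{\{H>2\mu\}}H\lesssim\sum_{t\le\ell}\int|\psi(tD)\pi f_t|^2\frac{\mu}{(\mu+\rho_t^2*H)^2}.
$$
Summing over the large dyadic $\mu$, and using \eqref{stable} to remove $\psi(tD)$,
\begin{equation}\label{ent}
\int H\log_+(H/C)\lesssim\sum_{t\le\ell}\int\frac{|\pi f_t|^2}{1+\rho_t^2*H}.
\end{equation}

Let $w_t=\rho^6_{[-t,t]^2}*f$, noting that $N_{d-1}=6$. We have $\zeta_Q(y)^2\le2\zeta_Q(y')^2+C|y-y'|^2/\ell^2$. Therefore, for $t\le\ell$ and $y\in\frac98Q$,
$$
\zeta_Q(y)^2w_t(y)\lesssim\rho^6_{[-t,t]^2}*(\zeta_Q^2f)(y)+\rho^4_{[-\ell,\ell]^2}*f(y).
$$
The last term is $O(1)$, so integrating in $y_1$ gives $\pi(1+w_t)\lesssim1+\rho_t^2*H$. By Cauchy--Schwarz, the integrand on the right of \eqref{ent} is then bounded by a multiple of $\pi\big(|f_t|^2\Psi_0(w_t)\big)$. Multiplying by $\ell$ and summing over $Q$, we find that
\begin{equation}\label{almost}
\int H_v\log_+(H_v/C)\lesssim\sum_t\int|f_t|^2\,\Psi_0(w_t).
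\end{equation}

It remains to sum in $v$, for which we return to the original coordinates. On the spectrum of $f_t$,
$$
|\xi_1+c_v\xi_2|\le\tfrac14|\theta_v\xi_2|\qquad\text{and}\qquad|\theta_v\xi_2|\approx1/t.
$$
Let $u'$ be any vertex other than the root on the path to $v$, including $v$, and let $u''$ be its parent. By \eqref{nest}, the ratio $|\xi_1+c_{u''}\xi_2|/|\theta_{u'}\xi_2|$ lies in $[\frac14,\frac94]$, and so $\kappa_{u'}(\xi)=1$. Let $K\in\K_u$ be the product of the $\kappa_{u'}$ along the path to $u$. Then $f_t$ is a sum of adapted multipliers applied to $\Delta^u_\s K(D)f$, over the boundedly many $\s\approx(t,|\theta_v|t)$. The corresponding boxes are comparable to the square used to define $w_t$, and each pair $(u,\s)$ arises from boundedly many pairs $(v,t)$. By \eqref{stable}, the sum of \eqref{almost} over $v$ is $O(\E_{d-1}(0))$, and so \eqref{entropy} follows from Lemma~\ref{energy}.
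\end{proof}

To complete the proof, we adjust the level to the size of $f$. Again we can suppose that $f$ is nonnegative, bounded and compactly supported. For $m\ge0$, let $\Lambda_m=2^{2^m}$ and let $f^m$ be the restriction of $f$ to the set where $\Lambda_m^4\le\log f<\Lambda_{m+1}^4$. Then $f-\sum_mf^m\le e^{16}$.

We apply Lemma~\ref{leaf} to $\Lambda_m^2f^m$, obtaining sets $U_m$ and functions $H_{v,m}$. By Theorem A,
$$
|U_m|\lesssim\Lambda_m^2\int f^m(\Log f)^d\le\int f^m(\Log f)^{d+\frac12}.
$$
Let $b_{v,m}$ be the restriction of $\Lambda_m^{-2}H_{v,m}$ to the set where $H_{v,m}>C\Lambda_m$. As $\log\Lambda_m\approx\Log\Log f$ wherever $f^m\neq0$, \eqref{entropy} gives
$$
\sum_v\|b_{v,m}\|_1\lesssim\int f^m\,\frac{(\Log f)^{d+1}}{\Log\Log f}.
$$
By \eqref{dom}, $A_r^vf^m\lesssim\Lambda_m^{-1}+A_{Cr}^vb_{v,m}$ almost everywhere outside $U_m$. Summing in $m$ before taking the supremum in $r$, we see that
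$$
M_vf\lesssim1+M_v\Big(\sum_mb_{v,m}\Big)\qquad\text{almost everywhere outside }\bigcup_mU_m.
$$
Each $M_v$ is of weak type $(1,1)$ with the same constant. Hence, for a large constant $C_1$,
$$
|\{M_\Omega f>C_1\}|\lesssim|\{\M_{\T'}f>1\}|+\sum_m|U_m|+\sum_{v,m}\|b_{v,m}\|_1\lesssim\int f\,\frac{(\Log f)^{d+1}}{\Log\Log f}.
$$
Applying this to $C_1f/\lambda$ completes the proof. \qed

\section{The sharpness of Theorems A and C}\label{sharp}

In this section we prove Theorem D. For tubes it is enough to test on the characteristic function of $S=[-1,1]^2$. For a large integer $q$, consider the sets
$$
\{x:r\le x_1<2r,\ |x_2-\theta x_1|\le2^{4q}/r\},
$$
where $r\in[2^{3q},2^{4q}]$ is dyadic and $\theta\in\Theta_d$ has $i_d\le q$. These slopes are $2^{-q}$--separated, so the sets are disjoint. There are at least $cq^{d+1}$ of them, and each has area $2^{4q+1}$. Each is contained, together with $S$, in a tube of direction $(1,\theta)$ and area $O(2^{4q})$. Thus
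\begin{equation}\label{bush}
|\{\M_{\Omega_{2,d}}{\bf 1}_S>c2^{-4q}\}|\gtrsim q^{d+1}2^{4q},
\end{equation}
which proves the second assertion of Theorem D.

Now append the standard vectors $e_3,\ldots,e_n$ to the frames of the planar tree of $\Theta_d$, and test on the cube $[-1,1]^n$. The maximal function is multiplied by $\prod_{a\ge3}(1+|x_a|)^{-1}$, up to constants. Summing over the dyadic sizes of the $|x_a|$ contributes $n-2$ further powers of $q$ to \eqref{bush}. So the exponent in Theorem A is always sharp.

For segments, such examples are far from extremal. Instead we give a small bias to a large number of lacunary frequencies. Riesz products of this kind are classical in the study of sums of lacunary sets (see \cite{Bo}). For a rational direction $\omega$, we let $E_\omega$ be the averaging operator over the closed geodesics of $\mathbb{T}^n$ in that direction. It retains the frequencies with $\xi\cdot\omega=0$.

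\begin{lemma}\label{riesz}
Let $k=d(n-1)$, let $m$ be a large integer, and define $q$ by $q^{d+1}=m^d\log m$. Then there are a finite set $\Omega'\subset\Omega_{n,d}$ and a continuous function $F$ on $\mathbb{T}^n$ such that
$$
0\le F\le e^{Cq},\qquad\int F\le1\qquad\text{and}\qquad\int\max_{\omega\in\Omega'}E_\omega F\ge\tfrac12m^k.
$$
\end{lemma}

\begin{proof}
We number the pairs $(a,l)$, where $2\le a\le n$ and $1\le l\le d$, by $\iota=1,\ldots,k$. Let $\Omega'$ consist of the $m^k$ directions $(1,\theta_2,\ldots,\theta_n)$ with
$$
\theta_a=\sum_{l=1}^d8^{-j_{a,l}},\qquad2\iota m<j_{a,l}\le(2\iota+1)m.
$$
Let $I=\{1,\ldots,(2k+1)m\}$ and let $J$ consist of the next $m$ integers. For each direction, the $k$ sets $J-j_{a,l}$ are disjoint subsets of $I$. Define $\gamma,\beta\in(0,1)$ by $m\gamma^2=32k\log m$ and $\gamma=2(\beta/2)^{d+1}$, so that $m\beta^2\approx q$. Let
$$
F_0(x)=\prod_{s\in I}\big(1+\beta\cos(2\pi8^sx_1)\big)\prod_{a=2}^n\prod_{t\in J}\big(1+\beta\cos(2\pi8^tx_a)\big).
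$$
We will repeatedly use that a sum $\sum c_s8^s$, with integers $|c_s|\le2$, vanishes only if every $c_s$ does. To begin with, it shows that $\int F_0=1$ and
$$
\int F_0^2=(1+\beta^2/2)^{|I|+(n-1)m}\le e^{C_0q}.
$$

The frequencies of $F_0$ have coordinates $\xi_1=\sum\epsilon_s8^s$ and $\xi_a=\sum\delta_{a,t}8^t$, with digits in $\{-1,0,1\}$. Each nonzero digit contributes a factor $\beta/2$ to the coefficient. We have $\xi\cdot\omega=0$ precisely when $\epsilon_{t-j_{a,l}}=-\delta_{a,t}$ for all $a,l,t$, and the remaining $\epsilon_s$ vanish. It follows that
$$
E_\omega F_0=\prod_{a=2}^nG_{\theta_a}(x_1,x_a),\qquad G_\theta(x,y)=\prod_{t\in J}\Big(1+\gamma\cos\big(2\pi8^t(y-\theta x)\big)\Big).
$$

These probability densities are almost mutually singular. Indeed, since $\sqrt{1+z}\le1+z/2-z^2/16$ for $|z|\le1$,
$$
\sqrt{1+\gamma\cos\alpha}\le1-\frac{\gamma^2}{32}+\frac\gamma2\cos\alpha-\frac{\gamma^2}{32}\cos2\alpha.
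$$
Multiplying out, we get $\int\sqrt{G_\theta}\le(1-\gamma^2/32)^m\le m^{-k}$. If $\theta\ne\theta'$, then $G_\theta$ and $G_{\theta'}$ are functions of linearly independent characters of $\mathbb{T}^2$, and so they are independent. Hence $\int\sqrt{G_\theta G_{\theta'}}\le m^{-2k}$. Moreover, $\int\sqrt{G_\theta G_{\theta'}}\,dy\le1$ for all $\theta$, $\theta'$ and $x$, by Cauchy--Schwarz. Thus, for $\omega\ne\omega'$,
$$
\int\min(E_\omega F_0,E_{\omega'}F_0)\le\int\sqrt{E_\omega F_0\,E_{\omega'}F_0}\le m^{-2k}.
$$
The maximum of finitely many nonnegative numbers is at least their sum minus the sum of their pairwise minima. Therefore $\int\max_\omega E_\omega F_0\ge m^k-1$.

Finally, let $F=\min(F_0,4e^{C_0q})$. Then $\int(F_0-F)\le1/4$, so this truncation reduces the integral of the maximum by at most $m^k/4$.
\end{proof}

We now use the freedom in the lengths of the segments to turn this $L^1$--norm into the measure of a level set. Replacing $F(x)$ by $F(Bx)$, where $B$ is a large power of two, we can suppose that $E_\omega F(x)$ is the average of $F(x-t\omega)$ over any unit interval of $t$. Write $F^*=\max_{\omega\in\Omega'}E_\omega F$. For a large integer $P$, let $f$ be the restriction of the periodic function $F$ to $[0,1]\times[-2P,2P]^{n-1}$. Considering $t\in[x_1-1,x_1]$, we see that
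\begin{equation}\label{transfer}
M_{\Omega_{n,d}}f(x)\ge\frac{F^*(x)}{2x_1},\qquad x\in[1,P]\times[-P,P]^{n-1}.
\end{equation}
When $P\ge\|F\|_\infty$, this gives
$$
|\{M_{\Omega_{n,d}}f>1\}|\ge(2P)^{n-1}\sum_{i=2}^P|\{x\in\mathbb{T}^n:F^*(x)>2i\}|\ge(2P)^{n-1}\Big(\frac{m^k}4-2\Big).
$$
On the other hand, $\int f\,\Phi(f)\le(4P)^{n-1}\Phi(e^{Cq})$. So weak type $L\Phi(L)$ implies that
$$
\Phi(e^{Cq})\gtrsim m^k\approx\Big(\frac{q^{d+1}}{\log q}\Big)^{n-1}.
$$
Consecutive values of $q$ are comparable and $\Phi$ is nondecreasing, so the proof of Theorem D is complete. \qed

\section{Differentiation of integrals and the $L^p$--norms}

It remains to prove Corollary E. The sufficiency of the conditions on $\Phi$ follows from Corollary B and Theorem C, by localising and approximating with continuous functions.

For the necessity we use Stein's method of random translations \cite{S1}. The argument is the same for segments and tubes. If the condition fails, then so does the weak type inequality, by Theorem D. For each $i\ge2$ we can therefore find a bounded, compactly supported $f_i\ge0$ and a bounded set $G_i$ with
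$$
|G_i|\ge4^i\int f_i\,\Phi(f_i)>0,
$$
such that at each point of $G_i$ some average of $f_i$, over a set of uniformly bounded diameter, exceeds one. After a dilation, $G_i$, the support of $f_i$ and these averaging sets all lie in a disc of diameter $1/i$.

For each $i$, place $\lceil1/|G_i|\rceil$ independent, uniformly distributed translates of this configuration on $\mathbb{T}^2$. By the Borel--Cantelli lemma and Fubini's theorem, there is an outcome in which almost every point lies in a translate of $G_i$ for infinitely many $i$. Let $f$ be the supremum of all the translates of all the $f_i$. As their integrals are summable, the supremum is attained almost everywhere, and so
$$
\int_{\mathbb{T}^2}f\le\int_{\mathbb{T}^2}f\,\Phi(f)\le\sum_{i\ge2}2\cdot4^{-i}<1.
$$
However, the upper limit of the averages of $f$ is at least one almost everywhere. Thus they fail to converge to $f$ on a set of positive measure.

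We turn to the norms. Suppose that $M$ is one of our maximal operators and is of weak type $L\Phi(L)$. Applying the inequality to $f{\bf 1}_{\{|f|>\lambda\}}$ and integrating in $\lambda$, we find that
$$
\|M\|_{p\to p}^p\lesssim\int_1^\infty\Phi(t)\,t^{-p}\,dt.
$$
Since $(p-1)^{p-1}\approx1$, the upper bounds follow from Corollary B and Theorem C.

For the lower bounds we can suppose that $p$ is close to one. By \eqref{bush},
$$
\|\M_\Omega{\bf 1}_S\|_p^p\gtrsim\sum_{q\ge C}q^{d+1}2^{-4q(p-1)}\approx(p-1)^{-d-2}.
$$
For segments, we choose $m$ in Lemma~\ref{riesz} so that $q\approx1/(p-1)$. Then $\int F^p\lesssim1$, and letting $P\to\infty$ in \eqref{transfer},
$$
\|M_\Omega\|_{p\to p}\gtrsim\|F^*\|_{L^p(\mathbb{T}^2)}\Big(\sum_{i\ge2}i^{-p}\Big)^{1/p}\gtrsim\frac{m^d}{p-1}\approx\frac1{(p-1)^{d+2}\log\frac2{p-1}}.
$$
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{B} M. Bateman, Kakeya sets and directional maximal operators in the plane, {\it Duke Math. J.} {\bf 147} (2009), 55--77.

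\bibitem{Bo} A. Bonami, \'Etude des coefficients de Fourier des fonctions de $L^p(G)$, {\it Ann. Inst. Fourier} {\bf 20} (1970), 335--402.

\bibitem{C} A. Carbery, Differentiation in lacunary directions and an extension of the Marcinkiewicz multiplier theorem, {\it Ann. Inst. Fourier} {\bf 38} (1988), 157--168.

\bibitem{ChF} S.-Y. A. Chang and R. Fefferman, The Calder\'on--Zygmund decomposition on product domains, {\it Amer. J. Math.} {\bf 104} (1982), 455--468.

\bibitem{CF} A. C\'ordoba and R. Fefferman, On differentiation of integrals, {\it Proc. Nat. Acad. Sci. U.S.A.} {\bf 74} (1977), 2211--2213.

\bibitem{DMR} E. D'Aniello, L. Moonens and J. Rosenblatt, Differentiating Orlicz spaces with rare bases of rectangles, arXiv:1808.07283.

\bibitem{D} I. Daubechies, Orthonormal bases of compactly supported wavelets, {\it Comm. Pure Appl. Math.} {\bf 41} (1988), 909--996.

\bibitem{DP} F. Di Plinio and I. Parissis, Maximal directional singular integrals, arXiv:2610.02483.

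\bibitem{JMZ} B. Jessen, J. Marcinkiewicz and A. Zygmund, Note on the differentiability of multiple integrals, {\it Fund. Math.} {\bf 25} (1935), 217--234.

\bibitem{KLP} E. Kroc, J. Lee and M. Pramanik, Directional maximal operators in the plane, arXiv:2608.23871.

\bibitem{Ma} H. Martikainen, The Zygmund conjecture and the geometry of multiparameter maximal operators, arXiv:2609.23895.

\bibitem{Mo} L. Moonens, Differentiating along rectangles, in lacunary directions, {\it New York J. Math.} {\bf 22} (2016), 933--942.

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, Differentiation in lacunary directions, {\it Proc. Nat. Acad. Sci. U.S.A.} {\bf 75} (1978), 1060--1062.

\bibitem{PR} J. Parcet and K. M. Rogers, Directional maximal operators and lacunarity in higher dimensions, {\it Amer. J. Math.} {\bf 137} (2015), 1535--1557.

\bibitem{PV} S. Petermichl and A. Volberg, Heating of the Ahlfors--Beurling operator: weakly quasiregular maps on the plane are quasiregular, {\it Duke Math. J.} {\bf 112} (2002), 281--305.

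\bibitem{SS} P. Sj\"ogren and P. Sj\"olin, Littlewood--Paley decompositions and Fourier multipliers with singularities on certain sets, {\it Ann. Inst. Fourier} {\bf 31} (1981), 157--175.

\bibitem{S1} E. M. Stein, On limits of sequences of operators, {\it Ann. of Math.} {\bf 74} (1961), 140--170.

\bibitem{S2} E. M. Stein, Note on the class $L\log L$, {\it Studia Math.} {\bf 32} (1969), 305--310.

\bibitem{Stein} E. M. Stein, {\it Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{Str} J.-O. Str\"omberg, Weak estimates on maximal functions with rectangles in certain directions, {\it Ark. Mat.} {\bf 15} (1977), 229--240.

\end{thebibliography}

\end{document}
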